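\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\Boxb}{\Box_b}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfz}{\mathsf z}
\newcommand{\sfd}{\mathsf d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
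\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{abstract}
We prove Gaussian estimates for the $\Boxb$-heat kernel, in every dimension and every form degree, on the boundary of any smoothly bounded convex domain of finite type. The same estimates hold globally on convex and on decoupled polynomial models. The Levi form need not be diagonalizable or have comparable eigenvalues, and in the intermediate degrees the estimates are sharp on the diagonal. For bounded convex domains we also prove a Mihlin--H\"ormander theorem for $\db_b+\db_b^*$ on $L^p$, $1<p<\infty$. Both results come from resolvent estimates for weighted Dirac operators on $\C^n$ that are uniform in the eccentricity of the underlying polydiscs.
\end{abstract}

\title{Heat Kernels and Spectral Multipliers for $\Box_b$ on Convex Hypersurfaces of Finite Type}
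\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:intro}
This article has two aims. The first is to find the size of the $\Boxb$-heat kernel on convex hypersurfaces of finite type in $\C^{n+1}$, for all $n$ and all form degrees. The second is to show that $\Boxb$ has an $L^p$ functional calculus on such a hypersurface when it is compact. For $n\geq2$ no single family of balls describes the kernel, and our estimates involve the intersections of two families.

\subsection{Polynomial models and convex domains in $\C^{n+1}$}
\begin{defn}
A real polynomial $P$ on $\C^n$ is \textbf{admissible} if the coordinates split into blocks so that $P(z)=\sum_i P^{(i)}(z^{(i)})$, where each $P^{(i)}$ is either convex and not affine on any complex line, or a subharmonic, nonharmonic polynomial of one complex variable.
\end{defn}
A single block is allowed, as in $|z_1|^4+|z_2|^6+|z_1+z_2|^8$. We treat two kinds of hypersurfaces.
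\begin{itemize}
\item[(A)] $M=\{(z,w)\in\C^n\times\C:\Imm w=P(z)\}$ with $P$ admissible. We put $t=\Ree w$, use the measure $dz\,dt$, and declare the $d\bar z_k$ orthonormal.
\item[(B)] $M$ is the boundary of a smoothly bounded convex domain in $\C^{n+1}$, and no complex line has contact of order greater than $m_0$ with $M$. This is equivalent to finite type \cite{Mc92}. We use the induced metric and surface measure.
\end{itemize}
Let $D=\db_b+\db_b^*$ act on forms of all degrees, so that $\Boxb=D^2$, and let $\pi_q$ be the projection onto $(0,q)$-forms. Write $\p_k=\p/\p z_k$, $\db_k=\p/\p\bar z_k$, $\epsilon_k=d\bar z_k\wedge$ and $\iota_k=\epsilon_k^*$. In case (A),
\[
D=\sum_k(\epsilon_k\bar L_k-\iota_kL_k),\qquad \bar L_k=\db_k-i(\db_kP)\p_t .
\]
Let $d$ be the control metric of $M$. It is complete, so $D$ is essentially self-adjoint, and the kernel of $e^{i\lambda D}$ is supported where $d\leq C|\lambda|$; see \cite{CM13}.

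\subsection{The $\Boxb$-heat kernel}
Let $H_q(s,x,a)$ be the kernel of $e^{-s\Boxb}$ on $(0,q)$-forms. In $\C^2$, Nagel and Stein \cite{NS01} proved that it decays rapidly. Gaussian decay was obtained by Nagel and M\"uller (unpublished), by Street \cite{St09}, and by Boggess and Raich \cite{BR}, who raised the problem of passing to higher dimensions.

Street's argument, which also yields a multiplier theorem, applies when the inverse of $\Boxb$ is a smoothing operator adapted to $d$. Koenig \cite{Ko02} proved that this is so when the Levi eigenvalues are comparable, and the underlying maximal estimates require such a hypothesis \cite{De78}. Without it, the main results on $\Boxb$ outside $L^2$ are the H\"older estimates of Fefferman, Kohn and Machedon \cite{FKM} for diagonalizable Levi forms, and the theory of Nagel and Stein \cite{NS06} for decoupled models. Both use a reduction of $\Boxb$ to scalar operators.

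On a convex hypersurface $\Boxb$ is in general a coupled system. McNeal and Stein \cite{MS97} estimated the Szeg\"o projection on functions, and there are integral solution operators for $\db_b$ with H\"older estimates \cite{Al05}. To our knowledge, neither Gaussian bounds nor a multiplier theorem was known on this class. We do not treat arbitrary domains of finite type, where even sup-norm estimates for $\db$ can fail \cite{Du26}.

\subsection{Weighted operators on $L^2(\C^n)$}\label{ss:weighted}
For a smooth real function $\Phi$ on $\C^n$ put
\[
D_\Phi=\sum_k\big(\epsilon_k(\db_k+\db_k\Phi)-\iota_k(\p_k-\p_k\Phi)\big),\qquad
\cL\Phi(z;v)=\sum_{j,k}\p_j\db_k\Phi(z)v_j\bar v_k .
\]
In case (A), the Fourier transform in $t$ turns $D$ into the family $D_{\lambda P}$, $\lambda\in\R$. For a form $u$, we apply Hermitian forms on $\C^n$ to $\iota u=(\iota_1u,\dots,\iota_nu)$ one coefficient at a time and add the results. Direct computation gives the Kohn--Morrey formula and a conjugation formula:
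\begin{align}
\|D_\Phi u\|^2&=\sum_k\|(\db_k+\db_k\Phi)u\|^2+2\int\cL\Phi(z;\iota u)\,dz,\qquad u\in C_c^\infty,\label{eq:KM}\\
e^{\chi}D_\Phi e^{-\chi}&=D_{\Phi-\chi}+2\sum_k(\p_k\chi)\iota_k .\label{eq:conj}
\end{align}
The error term in \eqref{eq:conj} contains only the contractions $\iota_k$, and these are what \eqref{eq:KM} controls. The commutators of $D$ with the CR function $w$ and with the fields $\bar L_k$ have the same property. For this reason the ratios of the Levi eigenvalues never enter our constants.

There is also a symmetry. Complex conjugation followed by $\prod_k(\epsilon_k+\iota_k)$ carries $D$ to $(-1)^nD$, reverses the sign of the frequency in $t$, and exchanges the degrees $q$ and $n-q$. \emph{Every statement below about positive frequencies therefore holds for negative frequencies with $q$ replaced by $n-q$.}

Several ingredients are adapted from earlier work. The polydiscs are McNeal's \cite{Mc94}, and the patching of bounded weights is Catlin's \cite{Ca87}. Perturbing a weight to obtain decay goes back to \cite{Ch91,BC00,Da15}. Regularity through commutators with a rescaled resolvent is in the spirit of \cite{Be77,DLM}. The Gaussian factor comes from finite propagation speed, as in \cite{Si04,St09}.

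\subsection{Outline of the article}
Section \ref{sec:results} states the results, and Section \ref{sec:geom} collects the geometry. In Section \ref{sec:res} we formulate the main resolvent estimate, Theorem \ref{thm:res}, and deduce the Gaussian bounds in case (A). Section \ref{sec:bounded} transfers them to case (B). The lower bound is proved in Section \ref{sec:lower} and the multiplier theorem in Section \ref{sec:mult}. Theorem \ref{thm:res} is proved in Section \ref{sec:proof}, using only Section \ref{sec:geom}.

\section{Results}\label{sec:results}
We write $A\les B$ if $A\leq CB$ with $C$ independent of the points and scales involved, and $A\sim B$ if $A\les B\les A$.

\subsection{The geometry of $M$}
If $P$ is admissible and has one block, let
\[
\Psi_z(v)=\frac1{2\pi}\int_0^{2\pi}P(z+e^{i\vartheta}v)\,d\vartheta-P(z).
\]
The set $\{\Psi_z\leq\delta\}$ is a circled convex body. Its John ellipsoid is the unit ball of a Hermitian norm $|\cdot|_{z,\delta}$. For several blocks, take the orthogonal sum of these norms.

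To each $a\in M$ we attach \emph{normal coordinates} $(z,w)$ centered at $a$, a polynomial $P_a$, and norms $|\cdot|_{a,\delta}$ on $\C^n$.

In case (A), translate $z$ and subtract a holomorphic polynomial in $z$ from $w$, so that $M=\{\Imm w=P_a(z)\}$ and $P_a$ has no pluriharmonic terms. This preserves $D$ and the measure. The norms are those of $P$ at the projection of $a$ to $\C^n$.

In case (B), use a unitary affine change so that $M=\{\Imm w=G_a(z,t)\}$ near $a$, where $G_a\geq0$ is convex and $G_a(0)=0$. Put $m=2m_0$, and let $P_a$ be the Taylor polynomial of $G_a(z,0)$ of degree $m-1$ plus $A|z|^m$. The Hessian of that Taylor polynomial is at least $-C|z|^{m-2}$ on $\C^n$. Hence $P_a$ is convex and admissible for a fixed large $A$. The norms are those of $P_a$ at $0$.

Let $\tau_1(a,\delta)\leq\dots\leq\tau_n(a,\delta)$ be the semi-axes of the unit ball of $|\cdot|_{a,\delta}$. If $x$ has normal coordinates $(z,w)$ at $a$, set
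\begin{gather*}
\varrho(x,a)=\inf\{\delta:|z|_{a,\delta}\leq1,\ |w|\leq\delta\},\qquad
V(a,\delta,r)=\delta\prod_{k=1}^n\min\{\tau_k(a,\delta),r\}^2,\\
\Lambda_k(a,r)=\inf\{\delta:\tau_k(a,\delta)\geq r\}\quad(1\leq k\leq n),\qquad \Lambda_{n+1}=0 .
\end{gather*}
Thus $\varrho$ is the quasi-distance that governs the Szeg\"o kernel, and $V$ is comparable to the volume of the part of a $\varrho$-ball where $|z|<r$. Finally, let
\[
q^*=\max\{q,n-q\}+1 .
\]

\subsection{Results}
Let $X^\nu$ denote a product of $\nu$ horizontal derivatives, each acting in either variable. These are the $L_k,\bar L_k$ in case (A), and covariant derivatives along fixed smooth complex tangential fields in case (B).

\begin{thm}\label{thm:heat}
Let $0\leq q\leq n$. Let $s>0$ in case (A) and $0<s\leq1$ in case (B). Put $\delta_*=\varrho(x,a)+\Lambda_{q^*}(a,\sqrt s)$. There is $c>0$ such that, whenever $\delta_*>0$,
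\begin{equation}\label{eq:heat}
|X^\nu\p_s^lH_q(s,x,a)|\leq \frac{C_{\nu,l}}{s^l\min\{\tau_1(a,\delta_*),\sqrt s\}^{\nu}}\,
\frac{e^{-c\,d(x,a)^2/s}}{V(a,\delta_*,\sqrt s)} .
\end{equation}
\end{thm}

\begin{thm}\label{thm:lower}
Let $1\leq q\leq n-1$, let $s$ be as above, and put $\delta=\Lambda_{q^*}(a,\sqrt s)$. There are constants $C,c>0$ such that the set $E=\{x:\varrho(x,a)\leq C\delta,\ |z|\leq C\sqrt s\}$, whose measure is comparable to $V(a,\delta,\sqrt s)$, satisfies
\[
\int_E\tr H_q(s,x,x)\,dx\geq c .
\]
\end{thm}

\begin{thm}\label{thm:mult}
In case (B), let $\fm:\R\to\C$ be smooth away from $0$, with $|\lambda^l\fm^{(l)}(\lambda)|\leq C_l$ for $\lambda\neq0$ and all $l\geq0$. Then $\fm(D)$ is bounded on $L^p(M)$ for $1<p<\infty$. Its norm is controlled by $|\fm(0)|$ and finitely many $C_l$.
\end{thm}

\begin{cor}\label{cor:app}
In case (B), let $1<p<\infty$.
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
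\item In every degree, $\Boxb$ has a bounded $H^\infty$ calculus on $L^p$ in every sector about the positive axis. In particular, $e^{-s\Boxb}$ is a bounded analytic semigroup on $L^p$.
\item In every degree, the orthogonal projections onto the ranges of $\db_b$ and $\db_b^*$ are bounded on $L^p$, and $\|\Boxb^{1/2}u\|_p\sim\|\db_bu\|_p+\|\db_b^*u\|_p$ for smooth $u$.
\item In degrees $1\leq q\leq n-1$, the Green operator maps $L^\infty$ to the H\"older--Zygmund space of order $2/m_0$.
\end{enumerate}
\end{cor}

\begin{rem}
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $n=1$, then $\delta_*=\varrho$ and $\tau_1(a,\varrho)\sim d$. After decreasing $c$, \eqref{eq:heat} becomes the Gaussian estimate of \cite{BR,St09}.
\item In case (A), a control ball has volume $|B_d(a,r)|\sim r^{2n}\Lambda_1(a,r)$ by \cite{NSW}. For $1\leq q\leq n-1$, Theorems \ref{thm:heat} and \ref{thm:lower} show that the familiar bound $|H_q|\les e^{-cd^2/s}/|B_d(a,\sqrt s)|$ holds if and only if $\tau_{q^*}\sim\tau_1$ uniformly. For $P=|z_1|^2+|z_2|^4$, $q=1$, $a=0$ and small $s$, the correct denominator is $s^5$, whereas $|B_d|\sim s^3$.
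\item We prove Theorem \ref{thm:mult} only in case (B), and we do not optimize the number of derivatives of $\fm$.
\end{enumerate}
\end{rem}

\section{Properties of the norms}\label{sec:geom}
\begin{lem}\label{lem:G}
Let $P$ be admissible of degree at most $m$. There is $C_0=C_0(n,m)$ with the following properties.
\begin{itemize}
\item[(G1)] If $|z'-z|_{z,\delta}\leq1$, then $C_0^{-1}|v|_{z,\delta}\leq|v|_{z',\delta}\leq C_0|v|_{z,\delta}$.
\item[(G2)] If $L\geq1$, then $C_0^{-1}L^{1/m}|v|_{z,L\delta}\leq|v|_{z,\delta}\leq C_0L^{1/2}|v|_{z,L\delta}$.
\item[(G3)] $\cL P(z;v)\leq C_0\delta|v|^2_{z,\delta}$.
\item[(G4)] For each $\delta$ there is a smooth real $b$ with $|b|\leq C_0$, $|\p b(z)v|\leq C_0|v|_{z,\delta}$ and
$\cL(\delta^{-1}P+b)(z;v)\geq C_0^{-1}|v|_{z,\delta}^2$.
\end{itemize}
\end{lem}

\begin{proof}
The properties pass to sums of blocks, so assume there is one block. By Jensen's formula and the equivalence of norms on polynomials of bounded degree,
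\[
\Psi_z(v)\sim\sup_{|\zeta|\leq1}\cL P(z+\zeta v;v).
\]
Hence $L^2\Psi_z(v)\les\Psi_z(Lv)\les L^m\Psi_z(v)$. This gives (G2) and (G3), and the displayed comparison gives (G1) when $n=1$.

Let $P$ be convex. Subtract its affine part at $z$, divide by $\delta$, and map the ellipsoid $\{|\cdot-z|_{z,\delta}\leq1\}$ onto the unit ball $B$ by a complex affine map. The result belongs to the set $\cK$ of convex polynomials $\Phi\geq0$ of degree at most $m$ with $\Phi(0)=0$ whose circular mean is at most $1$ on $B$ and at least $1$ on $\sqrt{2n}\,\p B$. A nonnegative trigonometric polynomial of degree $m$ is at most $2m+1$ times its mean, so $\cK$ is compact. A convex function that is affine on a complex line is affine on every parallel line, so no $\Phi\in\cK$ is affine on a complex line. Thus the function $\Psi_y(v)$ formed from $\Phi$ is positive and continuous on the compact set of $(\Phi,y,v)\in\cK\times B\times\p B$. This proves (G1).

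For (G4), we first find, for each normalized $\Phi$, a smooth function $\beta$ supported in $B$, with uniform $C^1$ bounds, such that
\begin{equation}\label{eq:beta}
\cL\beta(y;v)\geq c\,1_{\varepsilon B}(y)|v|^2-C\,1_B(y)\cL\Phi(y;v),
\end{equation}
where $c,C,\varepsilon$ are uniform.

If $\Phi\in\cK$, its zero set is convex and algebraic, hence a real subspace, and it contains no complex line. Choose complex linear coordinates $\zeta$ in which this subspace lies in $\{\Ree\zeta=0\}$, and put $h=3|\Ree\zeta|^2-|\Imm\zeta|^2$. Then $h$ is strictly plurisubharmonic, and $h-A\Phi<0$ on $\p B$ for large $A$. By compactness, finitely many pairs $(h,A)$ serve all of $\cK$, with $h-A\Phi\leq-3\kappa$ on $\p B$ and $h-A\Phi\geq-\kappa$ on $\varepsilon B$, for uniform $\kappa,\varepsilon>0$. Let $\chi$ be smooth and convex, zero on $(-\infty,-2\kappa]$, with $\chi'>0$ elsewhere. Then $\beta=1_B\,\chi(h-A\Phi)$ satisfies \eqref{eq:beta}.

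If $n=1$, the rescaled Laplacian is a nonnegative polynomial of size comparable to $1$. It is therefore bounded below on a disc of fixed small radius about some $y_0$ with $|y_0|\leq1/4$. Outside that disc take $\beta=\chi(-\log|y-y_0|)$, where $\chi=0$ on $(-\infty,\log\frac43]$ and $\chi''>0$ elsewhere. Extend $\beta$ smoothly across the disc. Again \eqref{eq:beta} holds.

By (G1), a maximal separated set gives points $z_i$ such that the ellipsoids $\{|z-z_i|_{z_i,\delta}\leq\varepsilon\}$ cover $\C^n$ while the ellipsoids $\{|z-z_i|_{z_i,\delta}\leq1\}$ have bounded overlap. A small multiple of the sum of the corresponding functions $\beta$ satisfies (G4).
\end{proof}

From (G1) and (G2) we get $\tau_k(a,\Lambda_k(a,r))\sim r$ and, for $L\geq1$,
\begin{equation}\label{eq:temp}
|z'-z|_{z,\delta}\leq L\quad\Longrightarrow\quad L^{-C}|v|_{z,\delta}\les|v|_{z',\delta}\les L^C|v|_{z,\delta}.
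\end{equation}
Given $a$ and $\delta$, we always rotate $z$ so that $|v|^2_{a,\delta}=\sum|v_k|^2/\tau_k^2$. Then
\begin{equation}\label{eq:N}
\delta^{-1}P_a(\tau_1y_1,\dots,\tau_ny_n)\ \text{ has uniformly bounded coefficients.}
\end{equation}
In case (A) this follows from (G1) and (G3). In case (B) the polynomial belongs to $\cK$, and the type condition gives
\begin{equation}\label{eq:radii}
\delta^{1/2}\les\tau_1\leq\tau_n\les\delta^{1/m_0}\qquad(\delta\les1).
\end{equation}

In case (B) we extend the norm to $\C^{n+1}$ by $|(z,w)|^2_{a,\delta}=|z|^2_{a,\delta}+|w|^2/\delta^2$, and call the new semi-axis $\tau_0=\delta$. We fix a small $\delta_0$, so that $\tau_0\leq\tau_1$ for $\delta\leq\delta_0$. The next lemma is a form of McNeal's engulfing property \cite{Mc94}.

\begin{lem}\label{lem:eng}
In case (B), if $x,a\in M$, $\delta\les1$ and $|x-a|_{a,\delta}\leq1$, then $|\cdot|_{x,\delta}\sim|\cdot|_{a,\delta}$ on $\C^{n+1}$.
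\end{lem}
\begin{proof}
We may take $\delta$ small. Fix a defining function of $M$, and let $\tau(x,v,\delta)$ be the largest $R$ such that its modulus is at most $\delta$ on $\{x+\zeta v:|\zeta|\leq R\}$. Use coordinates $(y,w')$ in which $|\cdot|_{a,\delta}$ is Euclidean. On bounded sets, the defining function divided by $\delta$ is a factor comparable to $1$ times $\Phi(y)-\Imm w'+o(1)$, with $\Phi\in\cK$. The polynomial $\Phi-\Imm w'$ is constant on no complex line. By compactness, $\tau(x,v,\delta)\sim1/|v|_{a,\delta}$. The same holds with $a$ replaced by $x$.
\end{proof}

\section{Resolvent estimates and the proof of Theorem \ref{thm:heat} on models}\label{sec:res}
Fix $a$ and $\delta$, and let $D_a$ be the operator $D$ of the model $\{\Imm w=P_a(z)\}$. Given $r>0$ and a \emph{center} $z^0\in\C^n$, put
\[
\rho_k=\min\{\tau_k,r\},\qquad\kappa_k=r/\rho_k,\qquad K=1+|z^0|_{a,\delta},
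\]
so that $\kappa_1\geq\dots\geq\kappa_n\geq1$. In the coordinates $z_k=z_k^0+\rho_ky_k$, $t=\delta\xi$, with $\phi=P_a/\delta$, the operator $rD_a$ becomes
\[
\cD=\sum_k\kappa_k(\epsilon_k\bar Z_k-\iota_kZ_k),\qquad
\bar Z_k=\p_{\bar y_k}-i\phi_{\bar y_k}\p_\xi,\quad Z_k=\p_{y_k}+i\phi_{y_k}\p_\xi .
\]
By \eqref{eq:N}, the coefficients of $\phi$ are $O(K^m)$ and those of $\phi_{y_k}$ are $O(K^m\rho_k/\tau_k)$. The numbers $\kappa_k$ and their ratios are unbounded.

For $k\in\Z$, let $\cS^k$ be the space of forms $u(y,\xi)$ whose frequencies in $\xi$ lie in $[\frac18,8]$ and whose polynomial multiples all lie in $H^k(\C^n\times\R)$. It carries the evident seminorms. For $0<|\Imm\zeta|\leq1$ put
\[
R(\zeta)=(\cD-\zeta)^{-1},\qquad\theta=|\Imm\zeta|/(1+|\zeta|).
\]
We call an operator $T$ between these spaces \emph{bounded} if each seminorm of $Tu$ is at most $C(K/\theta)^C$ times a seminorm of $u$. Here $C$ and the second seminorm must be independent of $a,\delta,r,z^0,\zeta$, and $\theta$ is omitted when there is no $\zeta$. We write $T=O(\varepsilon)$ if $\varepsilon^{-1}T$ is bounded, and use the same language for elements of the spaces.

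\begin{thm}\label{thm:res}
For all $k\in\Z$ and $1\leq l\leq n$, the operators $R(\zeta):\cS^k\to\cS^{k+1}$ and $\kappa_l\iota_lR(\zeta):\cS^k\to\cS^k$ are bounded.
\end{thm}

Every set of $q\geq1$ indices contains one that is at most $n-q+1$. Therefore
\begin{equation}\label{eq:gain}
\pi_qR(\zeta)=O(\kappa_{n-q+1}^{-1})\quad\text{on }\cS^k\qquad(q\geq1).
\end{equation}

\begin{cor}\label{cor:F}
Let $F$ be a Schwartz function on $\R$, and let $k,k'\in\Z$. Then $F(\cD)$ and $\kappa_l\iota_lF(\cD)$ are bounded from $\cS^k$ to $\cS^{k'}$. If $F$ is even and $q\geq1$, so is $\kappa_{n-q+1}^N\pi_qF(\cD)$, for every $N$.
\end{cor}
\begin{proof}
Use the formula of Helffer and Sj\"ostrand \cite{HS89},
\begin{equation}\label{eq:HS}
F(\cD)=\frac1\pi\int\db\tilde F(\zeta)R(\zeta)\,dA(\zeta),
\end{equation}
where $\tilde F$ is supported in $|\Imm\zeta|\leq1$ and $|\db\tilde F|\leq C_N\theta^N$ for all $N$. It shows that $F(\cD)$ is bounded on $\cS^k$. To gain derivatives, write $F(\cD)=R(i)^jF_j(\cD)$ with $F_j=(\lambda-i)^jF$. The factor on the left absorbs $\kappa_l\iota_l$. For even $F$, write
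\begin{equation}\label{eq:factor}
\pi_qF(\cD)=\big(\pi_qR(i)R(-i)\big)^N\big[(1+\lambda^2)^NF\big](\cD)
\end{equation}
and use \eqref{eq:gain}.
\end{proof}

Here and below, every bound involves only finitely many Schwartz seminorms of $F$. Theorem \ref{thm:heat} reduces to the following statement.

\begin{prop}\label{prop:kernel}
Let $F$ be even and Schwartz, let $r=\sqrt s$, and let $K_F$ be the kernel of $F(rD)$ on $(0,q)$-forms. In the setting of Theorem \ref{thm:heat},
\[
|X^\nu K_F(x,a)|\les\big(1+d(x,a)/r\big)\min\{\tau_1(a,\delta_*),r\}^{-\nu}\,V(a,\delta_*,r)^{-1}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:heat}]
Take $F(\lambda)=\lambda^{2l}e^{-\lambda^2}$ and $L=d(x,a)/r$. If $L\leq1$, apply the proposition. If $L>1$, multiply $\hat F$ by a smooth even function that vanishes on $[-c'L,c'L]$ and equals $1$ off $[-2c'L,2c'L]$. For small $c'$, finite propagation speed shows that $K_F$ is unchanged near $(x,a)$. Every Schwartz seminorm of the new function is $O(e^{-cL^2})$, and we apply the proposition to it.
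\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel} in case (A)]
Choose $\psi\in C_c^\infty(\frac12,2)$ with $\sum_{\delta\in2^\Z}\psi(\delta\lambda)=1$ for $\lambda>0$. With $D_t=-i\p_t$, the operator $F(rD)$ is the strong sum of the pieces $F(rD)\psi(\pm\delta D_t)$.

Use normal coordinates at $a$ and the center $z^0=0$. The kernel of a positive piece, with pole $a$, is $V(a,\delta,r)^{-1}F(\cD)f_\psi$. Here $f_\psi$ is the unit mass at $y=0$ times $\check\psi(\xi)$ times a constant form, so it is bounded in $\cS^{-n-1}$. The fields $\rho_1L_k$ and $\rho_1\bar L_k$ have bounded polynomial coefficients in $(y,\xi)$, and derivatives in the pole fall on $f_\psi$. By (G2) and \eqref{eq:N},
\begin{equation}\label{eq:compare}
\varrho(x,a)\les\delta(1+|y|+|\xi|)^C,\qquad \Lambda_{q^*}(a,r)\les\delta\kappa_{q^*}^m\quad(\text{if }q^*\leq n).
\end{equation}
Both $n-q+1$ and $q+1$ are at most $q^*$. Corollary \ref{cor:F} and the symmetry of \S\ref{ss:weighted} therefore bound $X^\nu$ of either piece by
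\begin{equation}\label{eq:piece}
C_N\min\{\tau_1(a,\delta),r\}^{-\nu}\,V(a,\delta,r)^{-1}(1+\delta_*/\delta)^{-N}.
\end{equation}
By (G2), the ratio of \eqref{eq:piece} to its value at $\delta=\delta_*$ is $\les\delta_*/\delta$ for $\delta\geq\delta_*$, and $\les(\delta/\delta_*)^{N-n-1-\nu}$ for $\delta\leq\delta_*$. Summing over $\delta$ finishes the proof.
\end{proof}

\section{The proof of Theorem \ref{thm:heat} on bounded domains}\label{sec:bounded}
In this section we are in case (B), and $0<r\leq1$.

\subsection{Isotropic estimates}
Let $S$ be the orthogonal projection onto $\ker D$. We use the standard $L^2$ theory on boundaries of finite type, namely closed range, subellipticity, and Sobolev regularity of the Szeg\"o projection \cite{Ca87,Kohn85,BS91,Ko04}. It gives, for each $k\geq0$, an integer $l$ such that
\begin{equation}\label{eq:sub}
\|Su\|_{H^k}\les\|u\|_{H^k},\qquad\|(I-S)u\|_{H^k}\les\|D^lu\|,
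\end{equation}
for $u\in H^k$ and for $u$ in the domain of $D^l$, respectively. Let $\triangle\geq0$ be a connection Laplacian on forms, and put $R_M(\zeta)=(rD-\zeta)^{-1}$.

\begin{lem}\label{lem:sob}
Let $k\in\Z$, $0<h\leq1$ and $A=(1+h^2\triangle)^{k/2}$. Uniformly in $h$ and $r$,
\[
\|AR_M(\zeta)A^{-1}\|\les\theta^{-C},\qquad\|AF(rD)A^{-1}-F(rD)\|\les r\quad(F\text{ Schwartz}).
\]
\end{lem}
\begin{proof}
By duality assume $k\geq0$. Since $A$ has scalar principal symbol, $ADA^{-1}=D+B$ with $B$ uniformly bounded on $L^2$. A Neumann series gives the first bound when $|\Imm\zeta|\geq2r\|B\|$. Otherwise $r^{-1}\les\theta^{-1}$. With $\zeta_0=i(1+2\|B\|)$ we then write
\[
R_M(\zeta)=\sum_{j<l}(\zeta-\zeta_0)^jR_M(\zeta_0)^{j+1}+(\zeta-\zeta_0)^lR_M(\zeta)R_M(\zeta_0)^l .
\]
The last term is a multiple of $S$ plus an operator that, by \eqref{eq:sub}, maps $L^2$ to $H^k$ with norm $\les(r\theta)^{-C}$. This proves the first bound. The second follows from \eqref{eq:HS} and the identity $AR_MA^{-1}-R_M=-r(AR_MA^{-1})BR_M$.
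\end{proof}

In each normal coordinate patch we trivialize the forms, preserving degrees, so that the $L^2$ norm becomes the flat one. Let $\chi$ be a cutoff of fixed size in the patch, equal to $1$ near the origin. A term is \emph{negligible} if it is $O(\delta^N)$ in $C^N(M)$, where $N$ can be prescribed. The terms accompanying it may depend on $N$.

A \emph{$\delta$-bump} at $x$ is a form $f$ with
\[
|(\delta\p)^\alpha f(x')|\leq C_{\alpha,N}\,\delta^{-2n-1}(1+|x'-x|/\delta)^{-N}\qquad\text{for all }\alpha,N .
\]
Let $\Xi=(\Xi_z,\Xi_t)$ be dual to $(z,t)$. Suppose that, in normal coordinates at every point near $x$, we have $f=\chi f'$ up to a negligible term, where $f'$ is a $\delta$-bump on $\C^n\times\R$. We say that $f$ has \emph{type $\pm$} if the spectrum of $f'$ lies in $\{\pm\delta\Xi_t\in[\frac14,4]\}$. It has \emph{type $0$} if that spectrum lies in $\{\delta|\Xi_z|\geq\frac18,\ \delta|\Xi|\leq4\}$. Polynomial factors do not enlarge a spectrum. By Taylor's formula, types are therefore preserved by $\delta\p$ and by multiplication by smooth functions.

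We use a Littlewood--Paley decomposition adapted to these types. Take a fine partition of unity $\chi_i$, and cutoffs $\tilde\chi_i$ equal to $1$ near the supports. Split the usual symbol on $\frac12\leq|\Xi|\leq2$ into three parts, supported in $\{\pm\Xi_t\geq|\Xi_z|\}$ and $\{|\Xi_t|\leq2|\Xi_z|\}$. This produces finitely many families
\[
\Delta^i_\delta=\tilde\chi_i\,p_i(-i\delta\p)\,\chi_i,\qquad\delta\leq\delta_0\text{ dyadic}.
\]
Each component of $\Delta_\delta^iu(x)$ is $\la u,f_x\ra$, where $f_x$ is a $\delta$-bump at $x$ of one of the three types. To see this, expand the changes of coordinates and frames by Taylor's formula at $x$. Up to a rotation in $z$, the linear part of the coordinate change is close to the identity. The operator $I-\sum_i\sum_{\delta\leq\min\{r,\delta_0\}}\Delta_\delta^i$ is given in the same way by $r$-bumps.

\begin{lem}\label{lem:bump}
If $f$ is a $\delta$-bump at $x$, $\delta\leq1$, and $F$ is Schwartz, then
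\[
|(\delta\p)^\alpha F(rD)f(x')|\les\delta^{-2n-1}\big(1+|x'-x|/(r+\delta)\big)^{-N}.
\]
If $F(0)=0$, the right side may be multiplied by $r/\delta$. If $f$ has type $0$, then, after removing a negligible term, it may be multiplied by $(\delta/r)^l$ for any $l$.
\end{lem}
\begin{proof}
Lemma \ref{lem:sob} with $h=\delta$ and Sobolev embedding give the case $N=0$. Let $L=|x'-x|/(r+\delta)\geq1$. Cut $f$ off at distance $|x'-x|/2$ from $x$, and cut $\hat F$ off at $cL$. Each change costs $O(L^{-N})$, and what remains vanishes near $x'$ by finite propagation speed.

If $F(0)=0$, write $F(rD)f=(r/\delta)(F/\lambda)(rD)\,\delta Df$.

In normal coordinates at $x$, the principal part of $D$ at the origin is $\sum(\epsilon_k\db_k-\iota_k\p_k)$. Its symbol is invertible on a spectrum of type $0$. So if $f$ has type $0$, then $f=\delta Dg+\delta f_1$ up to a negligible term, with $g$ and $f_1$ of type $0$. Iteration gives $f=(\delta D)^lg$ up to a negligible term, with $g$ a $\delta$-bump. Now apply the first claim to $\lambda^lF$.
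\end{proof}

\subsection{Comparison with the model}
Let $\delta\leq\min\{r,\delta_0\}$. We use normal coordinates at $a$, and the coordinates $(y,\xi)$ for a center with $K\les1$. Write $g=O_*(\varepsilon)$ if every $(y,\xi)$-derivative of $g$ is bounded on the patch by $\varepsilon$ times a fixed polynomial in $|y|+|\xi|$.

\begin{lem}\label{lem:E}
The trivialization can be chosen so that $rD=\cD+r\cE_0+\delta^{1/2}\cE_1$. Here $\cE_0$ and $\cE_1$ are first order operators with $O_*(1)$ coefficients that change the degree by $\pm1$, and $\cE_0$ contains no $y$-derivatives.
\end{lem}
\begin{proof}
By \eqref{eq:N} and \eqref{eq:radii}, $\db_kP_a=O_*(\delta/\tau_1)=O_*(\delta^{1/2})$. Since $t=\delta\xi$ and $\tau_n^{m-1}\les\delta$, Taylor's formula gives $G_a=O_*(\delta)$ and $\db_kG_a-\db_kP_a=O_*(\delta)$.

It also shows that $\p_tG_a$ differs by $O_*(\delta)$ from a polynomial in $z$ of degree less than $m$. Since $G_a\geq0$, we have $|\nabla G_a|^2\les G_a$. That polynomial is therefore $O(\delta^{1/2})$ on $\{|z|_{a,\delta}\leq1\}$. Hence $\nabla G_a=O_*(\delta^{1/2})$.

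In the frame $d\bar z_J$ we have $\db_b=\sum\epsilon_k\bar L_k$, where
\[
\bar L_k=\db_k+a_k\p_t,\qquad a_k=\frac{-i\db_kG_a}{1+i\p_tG_a}=-i\db_kP_a+O_*(\delta).
\]
In particular, $\rho_1\bar L_k$ has $O_*(1)$ coefficients in $(y,\xi)$. The Gram matrix of the $\bar L_k$ and the surface density are smooth functions of $\nabla G_a$, and they differ from the flat ones only at second order in $\nabla G_a$. Taking square roots gives a unitary trivialization $U=I+O_*(\delta)$.

Conjugation by $U$ changes $r\db_b$ by $r\delta/\rho_1$ times a first order operator with $O_*(1)$ coefficients, and $r\delta/\rho_1\les\delta^{1/2}$. The remaining difference from the model is $r\,O_*(\delta)\p_t=r\,O_*(1)\p_\xi$. Adding the adjoints proves the lemma.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $f$ be bounded in some $\cS^{k_0}$, and suppose that $f=O(\delta^{-C_k})$ in $\cS^k$ for each $k$. Let $F$ be Schwartz and $k\geq0$. Then, up to a negligible term,
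\[
F(rD)\chi f=\chi u,\qquad u=F(\cD)f+O(\delta^{1/m})\quad\text{in }\cS^k .
\]
If $F$ is even and $f$ has degree $q\geq1$, the first identity also holds with some $u=O(\kappa_{n-q+1}^{-N})$ in $\cS^k$.
\end{prop}
\begin{proof}
Replace the coefficients of $\cE_0,\cE_1$ by Taylor polynomials of high order at $a$. Since $|(z,t)|\les\delta^{1/m}(1+|y|+|\xi|)$, the new coefficients are bounded polynomials in $(y,\xi)$. On forms satisfying the hypotheses on $f$, the replacement has a negligible effect, and so does commuting $D$ with $\chi$. Now $\cE_0$ is bounded on every $\cS^k$, and so is $Q=(r\cE_0+\delta^{1/2}\cE_1)R(\zeta)$.

The operator $Q$ need not be small, but its square is. Let $\pi_+=I-\pi_0$. By \eqref{eq:gain}, $\pi_+R=O(\kappa_n^{-1})$. Suppose $g$ is bounded in $\cS^k$, $v=R(\zeta)\pi_+g$, and $p$ is a polynomial. Then $\|pv\|_{H^k}^2=\la v,v'\ra$ with $v'$ bounded in $\cS^{-k}$, and
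\[
\la v,v'\ra=\la g,\pi_+R(\bar\zeta)v'\ra=O(\kappa_n^{-1}).
\]
Thus $R\pi_+=O(\kappa_n^{-1/2})$. Since $\pi_0\cE_0\pi_0=0$, it follows that $R\cE_0R=O(\kappa_n^{-1/2})$. Also $r\kappa_n^{-1/2}=(r\rho_n)^{1/2}\les\delta^{1/m}$. Hence, on every $\cS^k$,
\[
RQ=O(\delta^{1/m}),\qquad Q^2=r\cE_0(RQ)+\delta^{1/2}(\cE_1R)Q=O(\delta^{1/m}).
\]

Put $\tilde R=R\sum_{j<2l}(-Q)^j$. It is bounded from $\cS^k$ to $\cS^{k+1}$, it satisfies \eqref{eq:gain}, and $\tilde R-R=O(\delta^{1/m})$ on $\cS^k$. Up to a negligible term, $(rD-\zeta)\chi\tilde Rf=\chi f-\chi Q^{2l}f$, and the last term is negligible for large $l$. By Lemma \ref{lem:sob}, $R_M(\zeta)\chi f-\chi\tilde R(\zeta)f$ is negligible, with constants polynomial in $1/\theta$.

The form $\tilde Rf$ again satisfies the hypotheses on $f$, so this step can be iterated. Insert it in
\[
F(rD)=R_M(i)^j\,\frac1\pi\int\db\tilde F_j(\zeta)R_M(\zeta)\,dA(\zeta),\qquad j>k-k_0 .
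\]
This gives the first claim. For the second, insert it also in the analogue of \eqref{eq:factor} for $rD$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel} in case (B)]
Write the unit mass at $a$ as an $r$-bump plus $\delta$-bumps of the three types, with $\delta\leq\min\{r,\delta_0\}$ dyadic. Derivatives in the pole act on these bumps.

If $f$ has type $+$, then $V(a,\delta,r)f'$ and its polynomial multiples are bounded in $L^1(dy\,d\xi)$. So it is bounded in $\cS^{-n-1}$, and Proposition \ref{prop:transfer} applies. The same is true after applying fields $\rho_1X$, whose coefficients we replace by Taylor polynomials. Since \eqref{eq:compare} holds on the patch, the bumps of type $\pm$ contribute \eqref{eq:piece}. We sum these terms as before.

By Lemma \ref{lem:bump}, all other terms, including the negligible ones, add up to $O(r^{-2n-1-\nu})$. This suffices, because $\delta_*\les d(x,a)+r$ and hence $V(a,\delta_*,r)\les r^{2n+1}(1+d(x,a)/r)$.
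\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}
By the symmetry of \S\ref{ss:weighted}, it is enough to carry out the construction on the model when $q^*=n-q+1$. Put $r=\sqrt s$. In case (B) we may assume that $s$ is small, since otherwise we can take $E=M$.

We first construct a CR function on the model. Let $\sigma\in[\frac18,8]$. Let $h(z)$ be a smooth function of $|z|^2_{a,L\delta}$, equal to $1$ near $0$ and supported where $|z|_{a,L\delta}\leq1$, with $0\leq h\leq1$. By (G1), (G2) and (G4), the weight
\[
2\sigma P_a/\delta+b/4+n\,h\log|z|^2_{a,L\delta}
\]
has Levi form $\ges|v|^2_{z,\delta}$ for a fixed large $L$. Solve $\db v=\db h$ with this weight by H\"ormander's theorem \cite{Ho65}. Then $f=h-v$ is entire, $f(0)=1$, and
\[
\int|f|^2e^{-2\sigma P_a/\delta}\,dz\les\prod_k\tau_k^2 .
\]
The function $fe^{-\sigma P_a/\delta}$ lies in the kernel of $D_{\sigma P_a/\delta}$. Hence the heat kernel of $D_{\sigma P_a/\delta}^2$ on functions is $\ges\prod\tau_k^{-2}$ at $(0,0)$, at all times.

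Take $\psi\geq0$ as in Section \ref{sec:res}, and for $r'\geq\tau_n$ let $g_{r'}=e^{-r'^2D_a^2}f_\psi$, in degree $0$. In the variables $(z_k/\tau_k,t/\delta)$, Corollary \ref{cor:F} shows that $g_{r'}$ and $r'D_ag_{r'}$ are bounded in the Schwartz space. We have just seen that $g_{r'}(0)\ges1$. A limit point $g$ as $r'\to\infty$ has the same bounds and satisfies $\bar L_kg=0$ on the model.

Let $\chi_0\in C_c^\infty(\C^n)$ equal $1$ near $0$, and put
\[
u=\chi_0(z/r)\,g\,d\bar z_{q^*}\wedge\dots\wedge d\bar z_n .
\]
In the coordinates $(y,\xi)$, $u$ is bounded in the Schwartz space and $|u(0)|\ges1$. The forms $\kappa_k\bar Z_ku$ are bounded because $g$ is CR. The forms $\kappa_k\iota_kZ_ku$ are bounded because $\kappa_k\les1$ for $k\geq q^*$. So $\|rDu\|\les\|u\|$. In case (B) the same holds for $\chi u$, by Lemma \ref{lem:E}.

Normalize $\|u\|=1$. Jensen's inequality gives $\la e^{-s\Boxb}u,u\ra\geq e^{-\|rDu\|^2}\geq2c$. If the constant in the definition of $E$ is large, then $\|u-1_Eu\|\leq c/2$. Therefore
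\[
\int_E\tr H_q(s,x,x)\,dx\geq\la1_Ee^{-s\Boxb}1_Eu,u\ra\geq c .\qquad\qed
\]

\section{Proof of Theorem \ref{thm:mult}}\label{sec:mult}
We are in case (B). We split $\fm(D)$ according to the frequency $1/\delta$ and the spectral scale $1/r$. The pieces are controlled by a two-parameter maximal function, and the sum over $r$ requires cancellation.

\subsection{A two-parameter maximal function}
For $\delta\les1$ let
\[
B(x;\delta,r)=\{x'\in M:|x'-x|_{x,\delta}<1,\ |x'-x|<r\}.
\]
In normal coordinates at $x$, this set is comparable to the box with sides $\min\{\tau_k,r\}$ in $z_k$ and $\min\{\delta,r\}$ in $t$. Let $\cM f(x)$ be the supremum of the averages of $|f|$ over these sets. It dominates the Hardy--Littlewood maximal function. The orientation of the boxes depends on both $x$ and $\delta$.

\begin{lem}\label{lem:max}
$\cM$ is bounded on $L^p(M)$ for $p>1$.
\end{lem}
\begin{proof}
Put $\Lambda_0(x,R)=R$ and $S_k(x,R)=B(x;\Lambda_k(x,R),R)$ for $0\leq k\leq n$. If $x'\in S_k(x,R)$, then $\Lambda_k(x',R)\sim\Lambda_k(x,R)$, by Lemma \ref{lem:eng} and (G2). So each family $S_k$ has the engulfing and doubling properties, and its maximal operator $M_k$ is bounded on $L^p$.

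Let $B=B(x;\delta,r)$. If $\delta>\delta_0$, $r<\tau_0$ or $r>\tau_n$, then $B$ is comparable to a set $S_0$ or $S_n$. Otherwise $\tau_j\leq r\leq\tau_{j+1}$ for some $0\leq j<n$. We show that the average of $|f|$ over $B$ is then $\les M_jM_{j+1}f(x)$.

For $x''\in B$, let $\delta''=\Lambda_{j+1}(x'',C_1r)$ and $S(x'')=S_{j+1}(x'',C_1r)$, with $C_1$ large. Then $\delta''\les\delta$. Hence $|x'-x|_{x,\delta}\les1$ and $|x'-x|\les r$ for $x'\in S(x'')$. Let $W$ be the span of the axes $j+1,\dots,n$ of $|\cdot|_{x'',\delta''}$, and let $\pi_W$ be the orthogonal projection onto $W$. On $W$ we have $|v|_{x,\delta}\les|v|/r$. By the description of $S(x'')$ as a box, the set
\[
S'=\{x'\in S(x''):|\pi_W(x'-x)|\leq\tau_j\}
\]
has measure $\ges(\tau_j/r)^{2(n-j)}|S(x'')|$.

Let $x'\in S'$ and $e=(I-\pi_W)(x'-x)$. Then $|e|_{x,\delta}\les1$ and $|e|\les r$. If $e\neq0$, it follows that $|v|_{x,\delta}\les|v|/|e|$ on $W\oplus\C e$. This space has dimension $n-j+1$, so it meets the span of the axes $0,\dots,j$ of $|\cdot|_{x,\delta}$ nontrivially. On that span $|v|_{x,\delta}\geq|v|/\tau_j$. Hence $|e|\les\tau_j$.

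Thus $S'\subset B^\circ:=S_j(x,C\tau_j)$. Moreover $|B^\circ|\sim(\tau_j/r)^{2(n-j)}|B|$. Consequently
\[
\frac1{|B|}\int_B|f|\les\frac1{|B^\circ|}\int_{B^\circ}\int_B|f(x'')|\frac{1_{S(x'')}(x')}{|S(x'')|}\,dx''\,dx' .
\]
By engulfing, the inner integral is $\les M_{j+1}f(x')$.
\end{proof}

\subsection{Cancellation}
In this subsection and the next we work on the model at $a$, with $\delta\leq\delta_0$. Put $\tau_{n+1}=\infty$. When $\tau_j\leq r<\tau_{j+1}$, where $0\leq j\leq n$, put
\[
\eta=\tau_j/r+r/\tau_{j+1}.
\]

\begin{lem}\label{lem:cancel}
Let $F$ be Schwartz with $F(0)=0$, and let $f$ be bounded in some $\cS^k$. Then $F(\cD)f$ is a sum of derivatives of Schwartz functions in the variables $y_l,\bar y_l$, $l>j$, and of a term that is $O(\eta^{1/4})$ in the Schwartz space.
\end{lem}
\begin{proof}
Write $F(\cD)f=\cD u$ with $u=(F/\lambda)(\cD)f$. Split each form as $v=v^\flat+v^\sharp$, where $v^\flat$ consists of the terms containing none of $d\bar z_1,\dots,d\bar z_j$. By Corollary \ref{cor:F}, the forms $\cD^iu$ and $\kappa_l\iota_l\cD^iu$ are bounded in the Schwartz space. In particular, $u^\sharp$ and $(\cD u)^\sharp$ are $O(\eta)$. We have
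\[
\cD^2=-\sum_k\kappa_k^2Z_k\bar Z_k-2i\sum_{k,l}\kappa_k\kappa_l\,\phi_{y_k\bar y_l}\,\epsilon_l\iota_k\p_\xi .
\]
Only the terms with $l\leq j<k$ take a $\flat$ form to a $\sharp$ form. For $k>j$ we have $\kappa_k=1$, and the coefficients of $\phi_{y_k}$ are $O(\eta)$. Therefore
\[
\|\cD u^\sharp\|^2=\la\cD^2u,u^\sharp\ra+2i\sum_{l\leq j<k}\la\phi_{y_k\bar y_l}\p_\xi\iota_ku^\flat,\kappa_l\iota_lu\ra=O(\eta).
\]
Now $\cD u=(\cD u)^\sharp+(\cD u^\sharp)^\flat+\sum_{k>j}(\epsilon_k\bar Z_k-\iota_kZ_k)u^\flat$. It follows that
\[
e=\cD u-\sum_{k>j}(\epsilon_k\p_{\bar y_k}-\iota_k\p_{y_k})u^\flat
\]
is $O(\eta^{1/2})$ in $L^2$. It is also bounded in the Schwartz space. Integration by parts gives $\|p\,\p^\alpha e\|^2=O(\eta^{1/2})$ for every polynomial $p$ and every $\alpha$.
\end{proof}

\subsection{A weighted inequality on the model}
Let $\varphi\in C_c^\infty(\frac18,8)$ be real and equal to $1$ on $[\frac14,4]$. Let $(F_r)$ be a finite family, indexed by dyadic numbers and bounded in $C_c^\infty(\{\frac12\leq|\lambda|\leq2\})$. Put
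\[
T_a=\sum_{r\geq\delta}F_r(rD_a)\varphi(\delta D_t),\qquad\la x\ra=(1+|z|^2_{a,\delta}+t^2/\delta^2)^{1/2},
\]
and, for $\omega\geq0$,
\[
\cN\omega(x)=\sup_{r\geq\delta,\ L\geq\la x\ra}\frac{L^{-N_0}}{V(a,\delta,r)}\int_{\la x'\ra\leq L,\ |z'-z|\leq Lr}\omega(x')\,dx' .
\]
Within the patch, the region of integration lies in $B(x;\delta',CLr)$ for some $\delta'\les\min\{L^C\delta,1\}$. That set has measure $\les L^CV(a,\delta,r)$, by Lemma \ref{lem:eng} and (G2). We can thus fix $N_0$ so that
\begin{equation}\label{eq:NM}
\cN\omega\les\cM\omega\ \text{ on the patch, if $\omega$ is supported there.}
\end{equation}

\begin{prop}\label{prop:weight}
For every $N$ and $p_1>1$ there is $N'$ such that, uniformly in $a$, $\delta$ and the number of terms,
\[
\int|T_au|^2\la x\ra^{-N'}\omega\,dx\les\int|u|^2\la x\ra^{-N}(\cN\omega^{p_1})^{1/p_1}\,dx .
\]
\end{prop}
\begin{proof}
It suffices to treat the terms with $\tau_j\leq r<\tau_{j+1}$ for one $j$. Write $x=(\sfp,\sfz)$, where
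\[
\sfp=(z_1/\tau_1,\dots,z_j/\tau_j,t/\delta),\qquad\sfz=(z_{j+1},\dots,z_n)\in\R^{\sfd},\qquad\sfd=2(n-j).
\]
Then $dx=\mathsf J\,d\sfp\,d\sfz$ and $V(a,\delta,r)=\mathsf Jr^\sfd$, with $\mathsf J=\delta\tau_1^2\cdots\tau_j^2$. Let $\Gamma=1+|\sfp-\sfp'|+|\sfz-\sfz'|/r$, and note that $\la x'\ra\les\la x\ra\Gamma$. In this proof $\p^\alpha$ is a product of the derivatives $\p_\sfp,\p_{\sfp'},r\p_\sfz,r\p_{\sfz'}$.

\emph{Step 1: the kernels.} Let $K_r(x,x')$ be the kernel of the $r$th term. Apply Corollary \ref{cor:F} with center $z'$, and to the adjoint with center $z$. This gives
\[
|\p^\alpha K_r|\les\min\{\la x\ra,\la x'\ra\}^{C(\alpha,L)}\,\mathsf J^{-1}r^{-\sfd}\,\Gamma^{-L}\qquad\text{for all }L .
\]
Put $k_r=\mathsf J\la x\ra^{-A}\la x'\ra^{N_1}K_r$, where $2N_1\geq N+N_0+2n+2$. If $A$ is large, then
\begin{equation}\label{eq:size}
|\p^\alpha k_r|\les\la x\ra^{-1}\la x'\ra^{-1}r^{-\sfd}\,\Gamma^{-\sfd-2}\qquad(|\alpha|\leq n+2).
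\end{equation}
In $\int\p^\alpha k_r\,d\sfz$, freeze $\la x\ra^{-A}$ and its derivatives at $\sfz=\sfz'$. The error carries a factor $r/\tau_{j+1}\leq\eta$. By Lemma \ref{lem:cancel}, the integral is therefore $\les\eta^{1/4}Y^C$, where $Y=(1+|\sfp|)\la x'\ra$. By \eqref{eq:size} it is also $\les Y^{-1}$. We take a geometric mean of these bounds, and argue in the same way for the adjoint. For some $\gamma>0$ we obtain
\begin{equation}\label{eq:mean}
\Big|\int\p^\alpha k_r\,d\sfz\Big|+\Big|\int\p^\alpha k_r\,d\sfz'\Big|\les\eta^\gamma .
\end{equation}
Note that $\sum_r\eta^\gamma\les1$.

\emph{Step 2: the slices.} Let $\p'$ be a product of at most $n+1$ derivatives $\p_\sfp$ and $\tau_j\p_\sfz$. Fix $\sfp,\sfp'$, and let $T'$ be the operator on $\R^\sfd$ with kernel $\sum_r\p'k_r$. Since $\tau_j\leq r$, \eqref{eq:size} shows that this is a standard Calder\'on--Zygmund kernel. By \eqref{eq:mean}, $T'1$ and $T'^*1$ are bounded. The $r$th term maps a normalized test function of scale $R$ to a function that is $O(\eta^\gamma+r/R)$ if $r\leq R$, and $O((R/r)^\sfd)$ if $r>R$. So $T'$ is weakly bounded. By the $T(1)$ theorem \cite{DJ84} and the inequality of C\'ordoba and Fefferman \cite{CF76},
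\begin{equation}\label{eq:CF}
\int|T'h|^2\omega_1\,d\sfz\les\int|h|^2(M_{\sfz}\omega_1^{p_1})^{1/p_1}\,d\sfz\qquad(\omega_1\geq0),
\end{equation}
uniformly in $\sfp,\sfp'$. Here $M_\sfz$ is the Hardy--Littlewood operator on $\R^\sfd$. When $\sfd=0$, \eqref{eq:CF} follows directly from \eqref{eq:mean}.

\emph{Step 3: the weight.} Put $g=\la x\ra^{-A}T_au$, $h=\la x\ra^{-N_1}u$ and $\omega_0=\la x\ra^{-A'}\omega$, where $A'=N_0+2n+2$. Let $\omega_1(x)$ be the average of $\omega_0$ over the box $x+\{|\sfp|\leq1,|\sfz|\leq\tau_j\}$. Sobolev's inequality on these boxes gives $\int|g|^2\omega_0\les\sum_{\p'}\int|\p'g|^2\omega_1$. By Cauchy--Schwarz in $\sfp'$ and \eqref{eq:CF},
\[
\int|g|^2\omega_0\,dx\les\int\la x'\ra^{2n+2}|h(x')|^2\int\big(M_\sfz\omega_1^{p_1}\big)^{1/p_1}(\sfp,\sfz')\,d\sfp\,dx' .
\]
Because $\omega_1$ is already averaged at scale $\tau_j$,
\[
M_\sfz\omega_1^{p_1}(\sfp,\sfz')\les\sup_{R\geq\tau_j}\frac1{\mathsf JR^\sfd}\int_{|\sfp''-\sfp|\leq1,\ |\sfz''-\sfz'|\leq R}\omega_0^{p_1}\,dx'' .
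\]
Here $\mathsf JR^\sfd\geq V(a,\delta,R)$. Split the region into the parts where $\la x''\ra\sim2^l$. Only $2^l\ges1+|\sfp|$ occurs, and on such a part $|z''-z'|\les2^l\la x'\ra R$. Hence the supremum is
\[
\les(1+|\sfp|)^{N_0-p_1A'}\la x'\ra^{N_0}\,\cN\omega^{p_1}(x').
\]
The integral in $\sfp$ converges, and the proposition follows with $N'=2A+A'$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:mult}}
Subtracting a constant, assume $\fm(0)=0$. Write $\fm(\lambda)=\fm_0(\lambda)+\sum_{r\leq1}F_r(r\lambda)$, with $r$ dyadic, the $F_r$ bounded in $C_c^\infty(\{\frac12\leq|\lambda|\leq2\})$, and $\fm_0$ bounded, compactly supported and zero at $0$. By \eqref{eq:sub} and duality, $\fm_0(D)$ is smoothing. The series converges strongly on $L^2$, so it suffices to bound its finite partial sums $T=\sum F_r(rD)$ uniformly. By duality we may take $p>2$.

Let $\Delta_\delta$ be one of the families $\Delta_\delta^i$. We claim that, for $p_1>1$ and uniformly in $\delta$,
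\begin{equation}\label{eq:main}
\int|\Delta_\delta Tu|^2\omega\les\int|u|^2\,\cM^*\omega,\qquad\cM^*\omega=\cM\omega+\big(\cM(\cM\omega)^{p_1}\big)^{1/p_1}.
\end{equation}
The components of $\Delta_\delta F_r(rD)u(x)$ are $\la u,\bar F_r(rD)f_x\ra$. Negligible terms are harmless, since $\cM\omega\ges\|\omega\|_1$.

Consider first the terms with $r<\delta$, and the terms with $r\geq\delta$ when $f_x$ has type $0$. By Lemma \ref{lem:bump}, their kernels are at most $\min\{r/\delta,\delta/r\}$ times an $L^1$-normalized, rapidly decreasing function of $|x-x'|/(r+\delta)$. Their sum satisfies \eqref{eq:main} by Cauchy--Schwarz.

By symmetry it remains to treat type $+$ with $\delta\leq r\leq1$. Cover $M$ by sets $B_a=B(a;\delta,\infty)$ such that the sets $B(a;c\delta,\infty)$ are disjoint. For $x\in B_a$, apply Proposition \ref{prop:transfer} in normal coordinates at $a$, with center the $z$-coordinate of $x$. Up to negligible terms,
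\begin{equation}\label{eq:split}
\sum_{r\geq\delta}\la u,\bar F_r(rD)f_x\ra=\la T_a(\chi u),\chi f_x'\ra+\delta^{1/m}\sum_{r\geq\delta}\la\chi u,g_{x,r}\ra,
\end{equation}
where $|g_{x,r}(x')|\les V(a,\delta,r)^{-1}(\la x'\ra+|z'-z|/r)^{-L}$ for every $L$. Also
\[
|f'_x(x')|\les\la x'\ra^{-N'}\delta^{-2n-1}(1+|x'-x|/\delta)^{-2n-2}.
\]
Use Cauchy--Schwarz, Proposition \ref{prop:weight} with the weight $\chi\cM\omega$, and \eqref{eq:NM}. They show that the square of the first term on the right of \eqref{eq:split}, integrated over $B_a$ against $\omega$, is
\[
\les\int|\chi u|^2\la x'\ra^{-N}\cM^*\omega\,dx' .
\]
Cauchy--Schwarz and \eqref{eq:NM} give the same bound for each $\la\chi u,g_{x,r}\ra$. There are $O(\log(1/\delta))$ of these, and the factor $\delta^{1/m}$ absorbs their number. By doubling, a given $x'$ has $\la x'\ra\leq L$ for only $O(L^C)$ of the points $a$. Summing over $a$, with $N$ large, proves \eqref{eq:main}.

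Choose $p_1<(p/2)'$. Lemma \ref{lem:max}, \eqref{eq:main} and duality give
\begin{equation}\label{eq:vv}
\Big\|\Big(\sum_\delta|\Delta_\delta Tu_\delta|^2\Big)^{1/2}\Big\|_p\les\Big\|\Big(\sum_\delta|u_\delta|^2\Big)^{1/2}\Big\|_p,\qquad2<p<\infty .
\end{equation}
Let $I=\sum_\delta\Theta_\delta$ be the Littlewood--Paley decomposition associated with $\triangle$, where $\Theta_\delta$ has frequency $1/\delta$. For $l\in\Z$, \eqref{eq:vv} shows that $u\mapsto(\Delta_\delta T\Theta_{2^l\delta}u)_\delta$ maps $L^p$ to $L^p(\ell^2)$ uniformly in $l$.

The second bound of Lemma \ref{lem:sob}, summed over $r$, shows that $T$ is uniformly bounded on $H^1$ and $H^{-1}$. So the same map has norm $\les2^{-|l|}$ when $p=2$. Interpolate between $2$ and an exponent larger than $p$, and sum over $l$. This gives $\|(\sum_\delta|\Delta_\delta Tu|^2)^{1/2}\|_p\les\|u\|_p$. The Littlewood--Paley inequality
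\[
\|v\|_p\les\|v\|_2+\sum_i\Big\|\Big(\sum_\delta|\Delta^i_\delta v|^2\Big)^{1/2}\Big\|_p
\]
completes the proof.\qed

\begin{proof}[Proof of Corollary \ref{cor:app}]
For (i), take $\fm(\lambda)=f(\lambda^2)$ and use Cauchy's estimates for $f$. For (ii), take $\fm=\sgn$. We have $\Boxb^{1/2}=\sgn(D)D$ and $D=\sgn(D)\Boxb^{1/2}$, and the two projections in degree $q$ are $\sgn(D)\pi_{q\mp1}\sgn(D)\pi_q$.

For (iii), \eqref{eq:sub} shows that the Green operator is a smoothing operator plus $\sum_{r\leq1}r^2F(rD)$, with $F\in C_c^\infty$ even. Let $f_x$ have degree $q$. By Lemma \ref{lem:bump} and Proposition \ref{prop:transfer}, up to negligible terms,
\[
\|F(rD)f_x\|_1\les(1+r/\delta^{1/m_0})^{-3}.
\]
Summing in $r$ gives $\|\Delta_\delta^i\Boxb^{-1}u\|_\infty\les\delta^{2/m_0}\|u\|_\infty$, as required.
\end{proof}

\section{Proof of Theorem \ref{thm:res}}\label{sec:proof}
Write $P=P_a$. It satisfies (G1)--(G4), since these properties involve only the Levi form.

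\subsection{A weighted $L^2$ estimate}
Let $\sigma\in[\frac18,8]$ and $\Phi=\sigma P/\delta$. Put $[v]_z^2=|v|^2_{z,\delta}+r^{-2}|v|^2$.

\begin{lem}\label{lem:agmon}
There is $c_2>0$ with the following property. Suppose $\psi$ is smooth, real and bounded, with $|\p\psi(z)v|\leq c_2\theta^2[v]_z$ and $|\cL\psi(z;v)|\leq c_2\theta^2[v]_z^2$. Then every $u$ in the domain of $D_\Phi$ satisfies
\[
\|e^\psi u\|+r\sum_k\|e^\psi(\db_k+\db_k\Phi)u\|+r\big\|e^\psi[\iota u]_z\big\|\les\theta^{-2}\|e^\psi(rD_\Phi-\zeta)u\| .
\]
\end{lem}
\begin{proof}
Since $C_c^\infty$ is a core, assume $u\in C_c^\infty$. Let $\varepsilon=c_1\theta^2\leq\frac18$ and $c_2=c_1/(2C_0)$. With $b$ from (G4), put
\[
\chi=\psi-\varepsilon b,\qquad v=e^\chi u,\qquad D'=D_{\Phi-\chi},\qquad E=\|rD'v\|+\|v\| .
\]
By (G4) and the plurisubharmonicity of $P$,
\[
\cL(\Phi-\chi)(z;\cdot)\geq\frac{\varepsilon}{2C_0}[\,\cdot\,]_z^2-\frac{\varepsilon}{C_0r^2}|\cdot|^2 .
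\]
Applying \eqref{eq:KM} to $D'$, we get
\begin{equation}\label{eq:coercive}
r\sum_k\|e^\chi(\db_k+\db_k\Phi)u\|+\varepsilon^{1/2}r\big\|[\iota v]_z\big\|\les E .
\end{equation}
Pointwise, $|\sum_k(\p_k\chi)\iota_kv|\les\varepsilon[\iota v]_z$. Since $D'$ is symmetric, $E\leq2\theta^{-1}\|(rD'-\zeta)v\|$. Combining these facts with \eqref{eq:conj} and \eqref{eq:coercive} gives
\[
E\leq2\theta^{-1}\|e^\chi(rD_\Phi-\zeta)u\|+C\theta^{-1}\varepsilon^{1/2}E .
\]
For small $c_1$ the last term is at most $E/2$. Since $e^\chi\sim e^\psi$, the lemma follows from \eqref{eq:coercive}.
\end{proof}

\subsection{The choice of weight}
For $l\geq0$ put $[v]_{(l)}^2=|v|^2_{z^0,2^l\delta}+4^{-l}r^{-2}|v|^2$. Let $0\leq h\leq1$ be smooth, with $h=0$ on $[0,\frac14]$ and $h=1$ on $[1,\infty)$. Given $N\geq1$, set
\[
\psi(z)=N\log2\sum_{l_0\leq l\leq l_1}h\big([z-z^0]^2_{(l)}\big).
\]
Where the $l$th term is not locally constant, we have $|z-z^0|_{z^0,2^l\delta}\leq1$. There (G1) and (G2) give $[v]_{(l)}\les2^{-l/m}[v]_z$. So $\psi$ satisfies the hypotheses of Lemma \ref{lem:agmon}, for all $l_1$, once $2^{l_0}\sim(CN/\theta^2)^m$.

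Let $Y=1+[z-z^0]_{z^0}$. By (G2), the $l$th summand is $1$ if $2^l\leq cY$, and it is $0$ if $2^l\geq CY^m$. In the limit $l_1\to\infty$ we therefore have
\[
\theta^{C}Y^N\les e^\psi\les Y^{mN}.
\]
Write $\la y\ra=1+|y|$. By \eqref{eq:temp},
\[
K^{-C}\la y\ra\les Y\les K^C\la y\ra,\qquad r[\iota u]_z\ges(K\la y\ra)^{-C}\sum_k\kappa_k|\iota_ku| .
\]
Apply Lemma \ref{lem:agmon}, let $l_1\to\infty$, and use Plancherel's theorem in $\xi$. For every $N$ we obtain an $N'$ such that
\begin{equation}\label{eq:basic}
\|\la y\ra^NRf\|+\sum_k\|\la y\ra^N\bar Z_kRf\|+\sum_k\kappa_k\|\la y\ra^N\iota_kRf\|\leq C(K/\theta)^C\|\la y\ra^{N'}f\|
\end{equation}
whenever the $\xi$-frequencies of $f$ lie in $[\frac18,8]$. Let $\mathcal X$ be the space of such $f$ for which all the norms on the right are finite.

\subsection{End of the proof of Theorem \ref{thm:res}}
Let $w=\xi+i\phi$. The operators $w,\bar Z_1,\dots,\bar Z_n$ commute with one another, and
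\[
[\cD,w]=-2i\sum_k\phi_{y_k}\kappa_k\iota_k,\qquad[\cD,\bar Z_l]=2i\sum_k\phi_{y_k\bar y_l}\,\p_\xi\,\kappa_k\iota_k .
\]
So every iterated commutator of $\cD$ with these operators has the form $\cA=\sum_kp_k(y,\bar y,\p_\xi)\kappa_k\iota_k$, where the $p_k$ are polynomials with coefficients $O(K^C)$. By \eqref{eq:basic}, the operators $R$, $\bar Z_kR$, $\kappa_k\iota_kR$ and $\cA R$ are bounded on $\mathcal X$.

We use the identity $[V,R]=R[\cD,V]R$ for $V=w,\bar Z_l$. It is legitimate on Schwartz functions with the stated frequencies, because $R$ preserves that class. Indeed, at a fixed frequency $\sigma$ the operator is elliptic in $y$, and its minimal and maximal domains agree. Induction with the fixed-frequency form of \eqref{eq:basic} then gives rapid decay of all $y$-derivatives. Smoothness in $\sigma$ follows from the resolvent identity, since $\cD$ is affine in $\sigma$ with polynomial coefficients. This class is dense in every $\cS^k$.

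Let $k\geq0$. We have $\xi=w-i\phi$ and $\p_{\bar y_l}=\bar Z_l+i\phi_{\bar y_l}\p_\xi$, and $\|\p_{y_l}v\|=\|\p_{\bar y_l}v\|$. So the seminorms of $\cS^k$ are equivalent, up to powers of $K$, to the $\mathcal X$-seminorms of $w^j\bar Z^\alpha u$ with $j\geq0$ and $|\alpha|\leq k$. Commuting to the right expresses $w^j\bar Z^\alpha R$ as a finite sum of terms
\[
R\,(\cA_1R)\cdots(\cA_iR)\,w^{j'}\bar Z^{\alpha'},\qquad j'\leq j,\quad|\alpha'|\leq|\alpha| .
\]
The first factor $R$ absorbs one further $\bar Z_l$, or a factor $\kappa_l\iota_l$. This proves the theorem for $k\geq0$.

Let $k<0$, and expand $(1-\Delta_y)^{|k|}=\sum_{|\alpha|\leq|k|}c_\alpha\p_{\bar y}^\alpha\p_y^\alpha$. Applying this to $(1-\Delta_y)^{-|k|}f$, we can write any $f\in\cS^k$ as $\sum_{|\alpha|\leq|k|}\bar Z^\alpha f_\alpha$, where the maps $f\mapsto f_\alpha$ are bounded from $\cS^k$ to $\cS^0$. Commuting to the left expresses $R\bar Z^\alpha$ as a finite sum of terms $\bar Z^{\alpha'}R(\cA_1R)\cdots(\cA_iR)$ with $|\alpha'|\leq|\alpha|$. Since $\iota_l$ commutes with $\bar Z^{\alpha'}$, both assertions follow from the case $k=0$.\qed

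\end{document}
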